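\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bs}{\mathbf s}
\newcommand{\bk}{\mathbf k}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\SL}{\mathrm{SL}_2(\RR)}
\newcommand{\SO}{\mathrm{SO}(2)}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\sys}{sys}

\title[The error term in counting geodesics on flat surfaces]
{The error term in counting geodesics on flat surfaces and the Kontsevich--Zorich cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exact order of the error term in the number of geodesics joining two generic points on a generic flat surface. In every stratum of genus at least two, the count up to length $R$ equals $\pi R^2+\kappa R^{2\Lambda}$ plus lower order terms. Here $\Lambda\in(1/2,1)$ is the mean square growth exponent of the Kontsevich--Zorich cocycle on the complement of the tautological plane, and $\kappa$ is a positive semi-definite kernel that is nonzero almost everywhere. For an arbitrary affine invariant manifold, square root cancellation holds if and only if $\Lambda\le 1/2$.
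\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Siegel--Veech constants describe the leading term of counting problems on flat surfaces. By work of Veech (\cite{Vee}) and of Eskin and Masur (\cite{EM}), the number $N(R)$ of saddle connections of length at most $R$ on a generic surface is asymptotic to $c\,\pi R^2$. Chen, M\"oller, Sauvaget and Zagier (\cite[Theorem~1.3]{CMSZ}) found that $c=(m_1+1)(m_2+1)$ for homology classes of saddle connections between two zeros of orders $m_1$ and $m_2$.

Much less is known about the next term. Zorich (\cite[Section~6.1 and Problem~11]{Zor06}) asked whether
\begin{equation}\label{eq:zorich}
\limsup_{R\to\infty}\frac{\log|N(R)-c\,\pi R^2|}{\log R}
\end{equation}
is less than two, and whether it is the same for almost all surfaces in a component of a stratum. Nevo, R\"uhr and Weiss (\cite{NRW}) answered the first question with a power saving that depends on an unspecified spectral gap. In this paper we determine the exponent~\eqref{eq:zorich} for saddle connections between two marked points, the case $m_1=m_2=0$. This is the higher genus version of the Gauss circle problem with a generic center.

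Let $\cM$ be the area one locus of an affine invariant manifold in a stratum of Abelian differentials of genus $g\ge2$, and let $\nu$ be its ergodic $\SL$-invariant probability measure (\cite{EMi}, \cite{EMM}). The main example is a connected component of a stratum with its Masur--Veech measure. We write $X$ for a flat surface $(X,\omega)$. Let $\cM^{(2)}$ be the space of triples $(X,x,y)$ with $X\in\cM$ and $x,y\in X$, provided with the measure $d\nu\,dx\,dy$, and let $\|\cdot\|$ be the norm of $L^2(\cM^{(2)})$. By a \emph{segment} we mean a straight segment that avoids the zeros of $\omega$. We set
\[
N(R)=N(X,x,y,R)=\#\{\text{segments from $x$ to $y$ of length at most $R$}\}.
\]

Let $g_t=\mathrm{diag}(e^t,e^{-t})$. Denote by $H^1_0\subset H^1(X,\RR)$ the symplectic complement of the plane spanned by $\mathrm{Re}\,\omega$ and $\mathrm{Im}\,\omega$, and by $|\cdot|_X$ the Hodge norm. We define
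\begin{equation}\label{eq:Lambda}
A_t(X)=\sup_{0\ne c\in H^1_0}\frac{|c|_{g_tX}}{|c|_X},\qquad
\Lambda=\limsup_{t\to\infty}\frac1{2t}\log\int_\cM A_t^2\,d\nu .
\end{equation}
Thus $\Lambda$ is the mean square version of the second Lyapunov exponent $\lambda_2$ of the Kontsevich--Zorich cocycle. Jensen's inequality gives $\Lambda\ge\lambda_2$.

\begin{Thm}\label{thm:main}
Suppose that $\cM$ does not consist of torus covers, for example that it is a component of a stratum. Then $1/2<\Lambda<1$, and there are $\delta>0$ and $\kappa\in L^2(\cM^{(2)})$ such that for almost every $(X,x,y)$
\begin{equation}\label{eq:main}
N(X,x,y,R)=\pi R^2+\kappa(X,x,y)\,R^{2\Lambda}+O(R^{2\Lambda-\delta}).
\end{equation}
The function $\kappa$ is nonzero almost everywhere. For almost every $X$ it is the kernel of a positive semi-definite operator on $L^2(X)$.
\end{Thm}

\begin{Cor}
For saddle connections between two marked points, the upper limit~\eqref{eq:zorich} is a limit and equals $2\Lambda$ almost everywhere on each component of a stratum of genus at least two.
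\end{Cor}

In particular the exponent is at least $2\lambda_2$, and the error term has constant sign for large $R$. For the hyperelliptic components $\lambda_2$ tends to one as $g\to\infty$ (\cite{EKMZ}), so no power saving can be uniform in the genus.

Theorem~\ref{thm:main} is one side of a dichotomy that holds for all affine invariant manifolds. To state it, let $\Delta\ge0$ be the hyperbolic Laplacian along the Teichm\"uller discs of $\cM^{(2)}$.

\begin{Thm}\label{thm:general}
For every $\cM$ we have $\Lambda<1$. There is a possibly empty or finite sequence $1>s_1>s_2>\dots>0$, with nonzero eigenfunctions $\Delta\kappa_j=\frac14(1-s_j^2)\kappa_j$, such that the remainder
$E(R)=N(R)-\pi R^2-\sum_j\kappa_jR^{1+s_j}$
satisfies
\begin{equation}\label{eq:poisson}
\|E(R)\|=O(R),\qquad
\lim_{P\to\infty}\frac1{\log P}\int_1^P\frac{\|E(R)\|^2}{\pi R^2}\,\frac{dR}R=1 .
\end{equation}
Moreover:
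\begin{itemize}
\item[i)] If $\Lambda>1/2$, then $s_1=2\Lambda-1$ and the conclusions of Theorem~\ref{thm:main} hold with $\kappa=\kappa_1$.
\item[ii)] If $\Lambda\le1/2$, then the sequence is empty, and $N(R)=\pi R^2+O(R^{1+\ve})$ almost everywhere for every $\ve>0$.
\end{itemize}
\end{Thm}

Equation~\eqref{eq:poisson} says that the remainder has, on average, exactly the variance of a Poisson process. Case~ii) does occur. For the Eierlegende Wollmilchsau the cocycle is isometric on $H^1_0$ (\cite{For06}), so that $\Lambda=0$.

On a closed orbit, smoothing the count removes the exceptional set of surfaces. For a function $\vp$ on $\RR^2$ we let $N_\vp(X,x,y)=\sum_\gamma\vp(\hol\gamma)$, where $\gamma$ runs over the segments from $x$ to $y$. We write $\vp_R(v)=\vp(v/R)$, and we regard radial functions as functions of $r=|v|$.

\begin{Thm}\label{thm:veech}
Let $X$ be any Veech surface of area one whose orbit has $\Lambda>1/2$, for example a non-arithmetic one such as the regular octagon. Then there are $\delta>0$ and a nonzero positive semi-definite kernel $\kappa_X$ such that for every radial $\vp\in C_c^\infty(\RR^2)$
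\[
N_{\vp_R}=R^2\int_{\RR^2}\vp+\Bigl(2\Lambda\int_0^\infty\vp(r)r^{2\Lambda-1}dr\Bigr)\kappa_X\,R^{2\Lambda}+O(R^{2\Lambda-\delta})
\quad\text{in }L^2(X\times X).
\]
\end{Thm}

Small eigenvalues are a familiar source of secondary terms. For saddle connections between the zeros of a Veech surface, see Burrin, Nevo, R\"uhr and Weiss (\cite{BNRW}). The main point here is that the relevant eigenvalue can be identified: it is $\Lambda(1-\Lambda)$. This rests on an exact identity (Proposition~\ref{prop:identity}) between two variances. One is the variance of the number of segments from $x$ to $y$ in all directions. The other is the variance of the number of crossings of a single horizontal segment with a single vertical one, which is governed by the cocycle as in the work of Zorich (\cite{Zor97}) and Forni (\cite{For02}) on deviations of ergodic averages.

The identity comes from a second moment formula modeled on those of Rogers (\cite{Rog}) and Schmidt (\cite{Sch}). Second moments of Siegel--Veech transforms were studied before in \cite{ACM}, \cite{AFM} and \cite{BF}. Our use of a wave equation follows Lax and Phillips (\cite{LP}). We also rely on two results from Avila and Gou\"ezel (\cite{AG}), namely the discreteness of the spectrum below $1/4$ and their form of the recurrence estimate of Eskin--Masur and Athreya (\cite{EM}, \cite{Ath}).

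\subsection*{Further directions}
We do not solve Zorich's problem for saddle connections between two true zeros of a generic surface in a stratum. Our theorems do cover true zeros on some affine invariant manifolds, since on a double cover of $X$ branched at $x$ and $y$ the two new zeros are joined by $2N(R)$ saddle connections of length at most $R$. In general the difficulty is that one cannot integrate over the endpoints while keeping the surface fixed. We also do not evaluate $\Lambda$ in closed form for any stratum. It would be interesting to know whether $\Lambda\to1/2$ along the non-hyperelliptic components as $g\to\infty$.

\subsection*{Organization of the paper}
Section~\ref{sec:cross} shows that $\Lambda$ governs the variance of crossing numbers. Section~\ref{sec:rogers} contains the second moment formula and the identity between the two variances. Section~\ref{sec:wave} gives the spectral expansion of the counting function and identifies its leading exponent. In Section~\ref{sec:cyl} we use pairs of cylinders to show that $\Lambda>1/2$. The proofs of the theorems above are completed in Section~\ref{sec:proofs}.

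\section{Crossing numbers and the cocycle}\label{sec:cross}

In this section we compare the cocycle with the fluctuations of the number of crossings of two long segments.

For $x\in X$ and $v\in\RR^2$ we write $x+v$ for the endpoint of the segment with holonomy $v$ that starts at $x$, when this segment exists. For fixed $v$ the map $x\mapsto x+v$ is defined almost everywhere and preserves area. A \emph{crossing} of $(X,x,y)$ is a pair $p,q>0$ with $x+(p,0)=y+(0,q)$. Taking the crossing point $z$ as a new variable gives
\begin{equation}\label{eq:cov}
\iint\sum_{\text{crossings}}\Phi(z,p,q)\,dx\,dy=\int_X\iint_{p,q>0}\Phi(z,p,q)\,dp\,dq\,dz .
\end{equation}
Let $I(a,b)$ be the number of crossings with $p\le a$ and $q\le b$, and let
\begin{equation}\label{eq:J}
J_L=\sum_{\text{crossings}}e^{-p-q/L}=\iint_{a,b>0}I(a,Lb)\,e^{-a-b}\,da\,db .
\end{equation}
By~\eqref{eq:cov} their means over $X\times X$ are $ab$ and $L$. The distribution of $I(a,b)$ on $\cM^{(2)}$ depends only on $ab$, by invariance under $g_t$.

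\begin{Thm}\label{thm:cross}
Let $\theta=\max(1,2\Lambda)$. For every $\ve>0$ we have
\begin{equation}\label{eq:varI}
\|I(a,b)-ab\|^2\ll_\ve(1+ab)^{\theta+\ve}.
\end{equation}
Moreover,
\begin{equation}\label{eq:theta}
\theta=\max\Bigl(1,\ \limsup_{L\to\infty}\frac{\log\|J_L-L\|^2}{\log L}\Bigr).
\end{equation}
\end{Thm}

The proof is given at the end of the section. We will use that $|c|_{GX}\le\|G\|\,|c|_X$ for $G\in\SL$, and that the Hodge norm is self-dual for the intersection form. In particular $1\le A_t\le e^t$ for $t\ge0$. We also use the following elementary facts, which hold uniformly for $X$ in a compact subset of the stratum.
\begin{itemize}
\item[(a)] Every class $c$ is represented by a closed one-form that vanishes near the zeros and whose $C^1$-norm in flat coordinates is $O(|c|_X)$. Hence the Poincar\'e dual of a closed curve of length $\ell$ has Hodge norm $O(\ell)$.
\item[(b)] Any two regular points are joined by a path consisting of $O(1)$ segments of length $O(1)$.
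\item[(c)] Two non-parallel segments of lengths $\ell$ and $\ell'$ cross $O((1+\ell)(1+\ell'))$ times.
\end{itemize}
For (a), modify the harmonic representative by an exact form near the zeros. For (c), note that two segments shorter than half the systole cross at most once.

\subsection{Excursions from a compact set}
For a compact set $K\subset\cM$ we put
\[
Q_K(t)=\int_{K\cap g_{-t}K}A_t^2\,d\nu .
\]
Given also a time step $T>0$, we let $B^\pm(n)$ be the set of $X\in K$ with $g_{\pm jT}X\notin K$ for $1\le j\le n$.

\begin{Lemma}\label{lem:exc}
For $0<\ve<1/2$ there are $T>0$ and compact sets $K\subset K'$ of positive measure such that for all $t\ge0$ and all integers $m,n\ge0$
\begin{equation}\label{eq:exc}
\int_{B^-(m)\cap g_{-t}B^+(n)}A_t^2\,d\nu\ll e^{-(1-\ve)(m+n)T}\,Q_{K'}(t).
\end{equation}
The set of $X$ whose orbit lies outside $K$ at all multiples of $T$ in a given time interval of length $t$ has measure $O(e^{-(1-\ve)t})$.
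\end{Lemma}

\begin{proof}
Let $h_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ and $V=\max(1,\sys^{-1-\ve/4})$, where $\sys$ is the length of the shortest saddle connection. By \cite[Section~6]{AG} there is $C\ge1$ such that
\begin{equation}\label{eq:margulis}
\int_0^1V(g_th_sX)\,ds\le Ce^{-(1-\ve/2)t}\,V(X)+C
\end{equation}
for all $X$ and all $t\ge0$. For $|s|\le1$ the matrix $h_s$ changes $V$ by a factor of at most~$3$. Choose $T$ such that $e^{2T}$ is an integer and $6Ce^{-\ve T/2}\le1$.

We claim that for $H\ge3e^T$ the set
\[
Z_n=\{s\in[0,1]: V(g_{jT}h_sX)>H\text{ for }1\le j\le n\}
\]
has measure $O(V(X)e^{-(1-\ve)nT})$. Divide $[0,1]$ into intervals of length $e^{-2jT}$, let $U_j$ be the union of those that meet $Z_j$, and put $v_j=\int_{U_j}V(g_{jT}h_sX)\,ds$. Let $j\ge1$, let $s_0$ be the left endpoint of one of the intervals of $U_j$, and let $Y=g_{jT}h_{s_0}X$. Then $V(Y)\ge e^T$. By~\eqref{eq:margulis}, the mean of $V(g_{(j+1)T}h_sX)$ over this interval is at most $2Ce^{-(1-\ve/2)T}V(Y)$, whereas $V(g_{jT}h_sX)\ge V(Y)/3$ on it. As $U_{j+1}\subset U_j$, we get $v_{j+1}\le e^{-(1-\ve)T}v_j$. Since $v_1\le2CV(X)$ and $V\ge1$, the claim follows. Conjugating by a quarter turn gives the same statement for negative times and the opposite horocycle.

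Now take $H\ge9e^T$ so large that $K=\{V\le H\}$ has positive measure, and let $K'=\{V\le9H\}$. In~\eqref{eq:exc} use $Y=g_tX$ as the variable of integration, replace $Y$ by $h_sY$, and average over $s\in[0,1]$. We have $g_{-\tau}h_s=h_{se^{-2\tau}}g_{-\tau}$. So this replacement changes $A_t$, and the values of $V$ along the past of $Y$, by factors of at most $3$. Applying the claim to the future of $Y$, we bound the left-hand side of~\eqref{eq:exc} by $O(e^{-(1-\ve)nT})$ times the integral of $A_t^2$ over
\[
\{X: V(X)\le3H,\ V(g_tX)\le3H,\ V(g_{-jT}X)>H/3\text{ for }1\le j\le m\}.
\]
The same argument with the opposite horocycle acting on $X$ gives~\eqref{eq:exc}.

The case $t=m=0$ shows that $\nu(B^+(n))\ll e^{-(1-\ve)nT}$. Since $g_T$ is ergodic, almost every orbit has a last visit to $K$ before a given time interval. Summing over the time of this visit gives the second statement.
\end{proof}

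\subsection{Bounds on a single surface}
The upper bound is a two-sided version of Zorich's decomposition of a long segment (\cite{Zor97}).

\begin{Lemma}\label{lem:upper}
Let $K$ be compact and let $0=\tau_{-1}\le\tau_0<\dots<\tau_m\le\tau_{m+1}=t$. Suppose that $X_j=g_{\tau_j}X\in K$ for $0\le j\le m$, and put $d_j=\tau_j-\tau_{j-1}$. Then for almost all $x,y\in X$
\[
|I(1,e^t)-e^t|\ll_K\sum_{0\le j\le k\le m}e^{d_j}\,A_{\tau_k-\tau_j}(X_j)\,e^{d_{k+1}} .
\]
\end{Lemma}

\begin{proof}
Let $\alpha_{-1}$ be the horizontal segment of length one from $x$, and let $\beta_{m+1}$ be the vertical segment of length $e^t$ from $y$. For $0\le j\le m$ choose paths $\alpha_j$ and $\beta_j$ with the same endpoints as $\alpha_{-1}$ and $\beta_{m+1}$ respectively, which satisfy~(b) on the surface $X_j$. We may assume that each $\alpha_j$ is in general position with respect to each $\beta_k$. For such paths we define the bilinear expression
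\[
D(\alpha,\beta)=\alpha\cdot\beta-\hol(\alpha)\wedge\hol(\beta),
\]
where $\alpha\cdot\beta$ is the algebraic intersection number. It is unchanged by $g_t$. We have to estimate $D(\alpha_{-1},\beta_{m+1})$, and telescoping shows that it equals
\[
\sum_{0\le j\le k\le m}D(\alpha_{j-1}-\alpha_j,\ \beta_{k+1}-\beta_k)
+\sum_{k=-1}^mD(\alpha_k,\beta_{k+1})-\sum_{k=0}^mD(\alpha_k,\beta_k).
\]
By~(c), the terms of the last two sums are $O(e^{d_{k+1}})$ and $O(1)$ respectively.

The curves in the first sum are closed. For closed curves on a surface of area one, $\hol\wedge\hol$ is the contribution of the tautological plane to the intersection number. So $D$ is the intersection number of the projections of their Poincar\'e duals to $H^1_0$. The curve $\alpha_{j-1}-\alpha_j$ has length $O(e^{d_j})$ on $X_j$. By~(a), its projection has Hodge norm $O(e^{d_j}A_{\tau_k-\tau_j}(X_j))$ on $X_k$. The curve $\beta_{k+1}-\beta_k$ has length $O(e^{d_{k+1}})$ on $X_k$. Pairing the two classes on $X_k$ proves the lemma.
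\end{proof}

For lower bounds we test the kernel $J_L$ against functions. We write $\|\cdot\|_X$ for the norm of $L^2(X\times X)$, and $\partial_1,\partial_2$ for the horizontal and vertical derivatives on $X$.

\begin{Lemma}\label{lem:test}
If $f_1,f_2$ are smooth functions on $X$ that vanish near the zeros, then
\[
\Bigl|\int_Xf_1f_2-\int_Xf_1\int_Xf_2\Bigr|\le\|J_L-L\|_X\;\|f_1+\partial_1f_1\|_{L^2}\;\|L^{-1}f_2+\partial_2f_2\|_{L^2}.
\]
\end{Lemma}

\begin{proof}
Let $\tilde f_1=f_1+\partial_1f_1$ and $\tilde f_2=L^{-1}f_2+\partial_2f_2$. For almost every $z$,
\[
\int_0^\infty e^{-p}\tilde f_1(z-(p,0))\,dp=f_1(z),\qquad
\int_0^\infty e^{-q/L}\tilde f_2(z-(0,q))\,dq=f_2(z).
\]
Thus~\eqref{eq:cov} gives $\iint(J_L-L)\tilde f_1(x)\tilde f_2(y)\,dx\,dy=\int f_1f_2-\int f_1\int f_2$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{Cor}\label{cor:lower}
For $K$ compact and $t\ge0$ we have $Q_K(t)\ll_K1+\|J_{e^t}-e^t\|^2$.
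\end{Cor}

\begin{proof}
Let $X,g_tX\in K$. Choose $c,c'\in H^1_0$ with $|c|_X=|c'|_{g_tX}=1$ and with intersection number $A_t(X)$. Represent $c$ as in~(a) on $X$, and $c'$ as in~(a) on $g_tX$. In flat coordinates $z_1,z_2$ of $X$ these forms are
\[
a_1\,dz_1+a_2\,dz_2\quad\text{and}\quad e^tb_1\,dz_1+e^{-t}b_2\,dz_2 ,
\]
where $a_i$, $b_i$, $\partial_1a_2$ and $e^t\partial_2b_1$ are bounded. Hence $A_t(X)\le e^t|\int a_2b_1|+O(1)$. Since $c\in H^1_0$, we have $\int a_2=0$. Lemma~\ref{lem:test} with $L=e^t$, $f_1=a_2$ and $f_2=b_1$ yields $A_t(X)\ll1+\|J_{e^t}-e^t\|_X$. Square and integrate.
\end{proof}

\subsection{Comparison of the growth rates}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Take $\ve,T,K,K'$ as in Lemma~\ref{lem:exc}, and put
\[
W(t)=\sup_{0\le s\le t}e^{(1+\ve)(t-s)}Q_{K'}(s).
\]
Note that $W(t)\gg e^{(1+\ve)t}$. We first show that for $t\ge0$
\begin{equation}\label{eq:both}
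\|I(1,e^t)-e^t\|^2+\int_\cM A_t^2\,d\nu\ll(1+t)^8\,W(t).
\end{equation}
Call $\tau\in T\ZZ$ a \emph{visit} of $X$ if $g_\tau X\in K$.

Suppose that $X$ has a visit in $[0,t]$. Let $\Xi(X)$ be the sum of
\[
e^{2(m+n)T}A_{\tau'-\tau}(g_\tau X)^2
\]
over all visits $\tau\le\tau'$ and all integers $m,n\ge0$ with
\[
mT\le\tau,\qquad nT\le t-\tau',\qquad g_\tau X\in B^-(m),\qquad g_{\tau'}X\in B^+(n).
\]
There are $O((1+t)^4)$ possible indices, so $\int\Xi\,d\nu\ll(1+t)^4W(t)$ by~\eqref{eq:exc}. Apply Lemma~\ref{lem:upper} to the sequence of all visits in $[0,t]$. The sum there has $O((1+t)^2)$ terms, and the square of each is $O(\Xi(X))$. The term with $j=0$ and $k=m$ is also an upper bound for $A_t(X)$. This bounds the contribution of these surfaces to~\eqref{eq:both}.

The surfaces without a visit in $[0,t]$ have measure $O(e^{-(1-\ve)t})$, so they contribute $O(e^{(1+\ve)t})$ to $\int A_t^2$. For such a surface let $\tau$ be the visit nearest to $[0,t]$, and suppose that its distance from $[0,t]$ lies in $[r,r+1)$. Fact~(c) on $g_\tau X$ gives $I(1,e^t)\ll e^{t+r}$. Since $I(1,e^t)$ has mean $e^t$, its variance on $X\times X$ is $O(e^{2t+r})$. By Lemma~\ref{lem:exc} the total contribution is
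\[
\ll\sum_{r\ge0}e^{2t+r}e^{-(1-\ve)(t+2r)}\ll e^{(1+\ve)t}.
\]
This proves~\eqref{eq:both}.

By the definition of $\Lambda$ we have $W(t)\ll e^{(\theta+\ve)t}$. As $\ve$ is arbitrary, \eqref{eq:varI} follows for $ab\ge1$. For $ab\le1$ it follows from $\|I(a,b)\|\le\|I(1,1)\|$.

Let $\theta'$ be the right-hand side of~\eqref{eq:theta}. Minkowski's inequality in~\eqref{eq:J} gives $\theta'\le\theta$. Conversely, Corollary~\ref{cor:lower} gives $W(t)\ll e^{(\theta'+\ve)t}$. So $2\Lambda\le\theta'+\ve$ by~\eqref{eq:both}, and therefore $\theta\le\theta'$.
\end{proof}

\section{A second moment formula}\label{sec:rogers}

In this section we show that pairs of crossings and pairs of segments are counted by the same measure on the real line.

\subsection{Pairs of crossings}
For a Borel set $B\subset\RR^2$ define
\[
\fl(B)=\int_\cM\int_X\#\{(p,q)\in B\smallsetminus\{0\}: z+(p,0)=z+(0,q)\}\,dz\,d\nu .
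\]
Given a crossing with crossing point $z$, every other crossing differs from it by a vector counted in this integrand. Thus~\eqref{eq:cov} shows that for $w\ge0$ supported in the positive quadrant
\begin{equation}\label{eq:paircross}
\Bigl\|\sum_{\text{crossings}}w\Bigr\|^2=\int_{\RR^2}w^2+\iint w(v)\,w(v+v')\,dv\,d\fl(v').
\end{equation}
By~\eqref{eq:varI}, the measure $\fl$ is therefore finite on bounded sets, and the mass of a disc grows at most polynomially with its radius.

The axes carry no mass, since almost no surface has a horizontal or vertical cylinder. Since $\nu$ is invariant under $\pm g_t$, the measure $\fl$ is invariant under $(p,q)\mapsto(ap,q/a)$ for all $a\in\RR^*$. Consequently
\begin{equation}\label{eq:l}
d\fl=\frac{dp}{|p|}\,d\fm(u)=\frac{dq}{|q|}\,d\fm(u),\qquad u=pq,
\end{equation}
for a measure $\fm$ on $\RR$ with $\fm(\{0\})=0$. The mass $\fm([-U,U])$ is finite and grows at most polynomially in $U$.

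\subsection{Pairs of segments}
Since $v\mapsto x+v$ is a local isometry, we have
\begin{equation}\label{eq:kernel}
\int_XN_\vp(X,x,y)f(y)\,dy=\int_{\RR^2}\vp(v)f(x+v)\,dv .
\end{equation}
In particular $F_\vp=N_\vp-\int\vp$ has mean zero in $y$. We write $v^\perp$ for the rotation of $v$ by $\pi/2$.

\begin{Prop}\label{prop:rogers}
Let $f\ge0$ be a Borel function on $\RR^2\times\RR^2$, and let $\gamma,\gamma'$ run over the segments from $x$ to $y$. The integral of $\sum_{\gamma,\gamma'}f(\hol\gamma,\hol\gamma')$ over $\cM^{(2)}$ equals
\[
\int_{\RR^2}f(v,v)\,dv+\int_\RR\int_{\RR^2}\int_\RR f\Bigl(v,\ \sigma v+u\frac{v^\perp}{|v|^2}\Bigr)\,d\sigma\,dv\,d\fm(u).
\]
\end{Prop}

\begin{proof}
The pairs with $\gamma=\gamma'$ give the first term. For fixed $X$ and $x$, the integral over $y$ of the remaining terms is the integral of $f\,dv$ over the set
\[
\{(v,w): v\ne w,\ x+v=x+w\}.
\]
This set is a countable union of open pieces of planes on which $w-v$ is a nonzero constant. Write $v=p\,(1,s)$ and $w=q\,(s',1)$. Outside a null set, $s$ and $s'$ are local coordinates on such a plane, and $dv=|pq|\,|1-ss'|^{-1}ds\,ds'$. So the integral equals
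\[
\iint\ \sum_{(p,q)\ne0:\ x+p(1,s)=x+q(s',1)}f(v,w)\,\frac{|pq|}{|1-ss'|}\ ds\,ds' .
\]

For fixed $s,s'$ with $ss'\ne1$, an element of $\SL$ maps $(1,s)$ to $(1,0)$ and $(s',1)$ to $(0,1-ss')$. Hence, after integration over $X$ and $x$, the points $(p,(1-ss')q)$ are distributed according to $\fl$. With $u=pq(1-ss')=v\wedge w$ and~\eqref{eq:l} we obtain
\[
\int f(v,w)\,\frac{|u|}{|p|(1-ss')^2}\,dp\,ds\,ds'\,d\fm(u).
\]
Finally fix $u$ and write $w=\sigma v+(0,u/p)$. Then $\sigma=us'/(p^2(1-ss'))$, so
\[
dv\,d\sigma=\frac{|u|}{|p|(1-ss')^2}\,dp\,ds\,ds'.
\]
Replacing $(0,u/p)$ by $uv^\perp/|v|^2$ only translates $\sigma$.
\end{proof}

Suppose that $\vp$ is supported in the disc $|v|\le\rho$. Using $2|\vp(v)\vp(w)|\le\vp(v)^2+\vp(w)^2$ on this disc and the symmetry between $\gamma$ and $\gamma'$, we deduce that
\begin{equation}\label{eq:L2}
\Bigl|\,\|N_\vp\|^2-\int\vp^2\Bigr|\le2\rho\,\fm([-\rho^2,\rho^2])\int\frac{\vp(v)^2}{|v|}\,dv .
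\end{equation}

\subsection{The identity between the two variances}
Let $\mathcal V(R)=\|F_\vp\|^2$ for the Gaussian $\vp(v)=e^{-|v|^2/R^2}$.

\begin{Prop}\label{prop:identity}
We have $\mathcal V(R)/R^2\to\pi/2$ as $R\to0$. For all $L>0$,
\begin{equation}\label{eq:identity}
\frac{\|J_L-L\|^2}{L}=\frac14+\frac1{\pi^2}\int_0^\infty e^{-R^2/2L}\Bigl(\frac{\mathcal V(R)}{R^2}-\frac\pi2\Bigr)\frac{dR}R ,
\end{equation}
and the integral converges absolutely.
\end{Prop}

\begin{proof}
Put $\Psi(q)=\int e^{-|u|/q}d\fm(u)$. We apply~\eqref{eq:paircross} to $w=e^{-p-q/L}$, whose autocorrelation is $\frac L4e^{-|p|-|q|/L}$. By~\eqref{eq:l},
\[
\|J_L\|^2=\frac L4+\frac L2\int_0^\infty e^{-q/L}\,\Psi(q)\,\frac{dq}q .
\]
This is finite by~\eqref{eq:J} and~\eqref{eq:varI}. Subtracting $L^2$ amounts to replacing $\Psi(q)$ by $\Psi(q)-2q$.

Next we apply Proposition~\ref{prop:rogers} to the Gaussian. The integral over $\sigma$ and $v$ is
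\[
2\pi^{3/2}R\int_0^\infty e^{-(r^2+u^2/r^2)/R^2}\,dr=\pi^2R^2e^{-2|u|/R^2}.
\]
After subtracting $(\pi R^2)^2$ we find
\[
\frac{\mathcal V(R)}{R^2}=\frac\pi2+\pi^2\bigl(\Psi(R^2/2)-R^2\bigr).
\]
The first claim follows from $\Psi(q)\to0$ as $q\to0$, and the second from the substitution $q=R^2/2$.
\end{proof}

\section{The spectral expansion}\label{sec:wave}

In this section we expand the counting function in terms of the spectrum of $\Delta$ and identify the leading exponent.

\subsection{The spectrum}
The action of $\SL$ on $\cM^{(2)}$ is ergodic. Indeed, conjugation by $g_{\pm t}$ contracts the horizontal and vertical flows acting on either marked point. By Mautner's lemma an invariant $L^2$-function is invariant under these four flows. It thus depends only on $X$, and so it is constant.

The measure on $\cM^{(2)}$ is an affine measure in a stratum with two marked points. By the Main Theorem of \cite{AG}, for every $\eta>0$ the spectrum of $\Delta$ in $[0,1/4-\eta]$ consists of finitely many eigenvalues of finite multiplicity.

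We work with the self-adjoint operator $S=1-4\Delta$ on the $\SO$-invariant functions in $L^2(\cM^{(2)})$. Let $\mathcal H_+$ and $\mathcal H_-$ be its spectral subspaces for $(0,1]$ and $(-\infty,0]$. We set $\bs=\sqrt S$ on $\mathcal H_+$ and $\bk=\sqrt{-S}$ on $\mathcal H_-$. The operator $\bs$ has discrete spectrum, except for a possible accumulation at zero. By ergodicity its eigenspace for the eigenvalue one consists of the constants.

\subsection{The wave equation}

\begin{Prop}\label{prop:wave}
Let $\vp$ be a bounded radial function supported in $|v|\le2$, and put $[\vp]^2=\int\vp(v)^2|v|^{-1}dv$. Then there are $\xi\in\mathcal H_+$ and $\zeta^\pm\in\mathcal H_-$ of norm $O([\vp])$ such that for all $R>0$
\begin{equation}\label{eq:wave}
R^{-1}F_{\vp_R}=R^{\bs}\xi+R^{i\bk}\zeta^++R^{-i\bk}\zeta^- .
\end{equation}
\end{Prop}

\begin{proof}
For fixed $R$ the left-hand side is continuous in the norm $[\vp]$, by~\eqref{eq:L2}. The vectors constructed below depend linearly on $\vp$, so we may assume that $\vp$ is smooth.

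For $G\in\SL$ we have $N_\vp(G(X,x,y))=N_{\vp\circ G}(X,x,y)$. By~\eqref{eq:L2} this depends smoothly on $G$ in $L^2$, and we may differentiate $\vp\circ G$ instead. For fixed $v$, the function $Y=|Gv|^{-2}$ is the height in an upper half-plane model of $\SO\backslash\SL$. On functions of the height, $\Delta=-Y^2\partial_Y^2$. In terms of $r=Y^{-1/2}$ this gives
\begin{equation}\label{eq:S}
SF_\vp=F_{(r\partial_r+1)^2\vp}.
\end{equation}
Hence $U(t)=e^{-t}F_{\vp_{e^t}}$ solves the wave equation $U''=SU$. By~\eqref{eq:L2} we also have
\begin{equation}\label{eq:past}
\|U(t)\|\ll[\vp]\qquad\text{for }t\le0 .
\end{equation}

We now solve the equation on spectral subspaces of $S$. For the interval $[\eta,1]$ the solution is $e^{t\bs}\xi+e^{-t\bs}\xi'$, and~\eqref{eq:past} forces $\xi'=0$. Letting $\eta\to0$, we see that the component of $U(t)$ in $\mathcal H_+$ is $e^{t\bs}\xi$, where $\xi$ is the component of $U(0)$.

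On the kernel of $S$ the solution is affine in $t$, hence constant by~\eqref{eq:past}. We include this constant in $\zeta^+$.

For the interval $[-1/\eta,-\eta]$ the solution is $e^{it\bk}\zeta_\eta^++e^{-it\bk}\zeta_\eta^-$. The mean of its squared norm over $t\le0$ is $\|\zeta^+_\eta\|^2+\|\zeta^-_\eta\|^2$, which is $O([\vp]^2)$ by~\eqref{eq:past}. The vectors $\zeta^\pm_\eta$ are compatible under spectral projection, so they converge as $\eta\to0$.
\end{proof}

The logarithmic means of $\|R^{i\bk}\zeta^++R^{-i\bk}\zeta^-\|^2$ towards $R=0$ and towards $R=\infty$ exist and are equal. Indeed, by the mean ergodic theorem both are
\begin{equation}\label{eq:mean}
\|\zeta^+\|^2+\|\zeta^-\|^2+2\,\mathrm{Re}\,\langle P_0\zeta^+,\zeta^-\rangle ,
\end{equation}
where $P_0$ is the projection to the kernel of $\bk$. Moreover $R^\bs\xi\to0$ as $R\to0$. So if the squared norm of the left-hand side of~\eqref{eq:wave} has a limit as $R\to0$, then this limit equals~\eqref{eq:mean}.

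\subsection{The leading exponent}
We apply Proposition~\ref{prop:wave} to the characteristic function of the unit disc. Write $\xi=\sum_j\kappa_j$, where the $\kappa_j$ are nonzero eigenvectors of $\bs$ with eigenvalues $s_1>s_2>\cdots$. Since $F(R)=N(R)-\pi R^2$ is orthogonal to the constants, all $s_j$ are less than one. We obtain
\begin{equation}\label{eq:expansion}
F(R)=\sum_j\kappa_jR^{1+s_j}+E(R),\qquad E(R)=R\,(R^{i\bk}\zeta^++R^{-i\bk}\zeta^-).
\end{equation}
By~\eqref{eq:L2} we have $\|F(R)\|^2/R^2\to\pi$ as $R\to0$. Hence the mean~\eqref{eq:mean} equals $\pi$, which proves~\eqref{eq:poisson}.

\begin{Prop}\label{prop:top}
If $\xi=0$, then $\|J_L-L\|^2=o(L\log L)$ and $\Lambda\le1/2$. If $\xi\ne0$, then $2\Lambda=1+s_1$.
\end{Prop}

\begin{proof}
The centered count for the Gaussian $e^{-|v|^2/R^2}$ is $\int_0^\infty F(R\rho)\,2\rho e^{-\rho^2}d\rho$. It therefore has an expansion of the form~\eqref{eq:wave}, with $\xi$ replaced by $\Gamma(\frac{3+\bs}2)\xi$. Thus
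\[
\frac{\mathcal V(R)}{R^2}=\sum_j\Gamma\Bigl(\frac{3+s_j}2\Bigr)^2\|\kappa_j\|^2R^{2s_j}+w(R),
\]
where $w$ is bounded. By~\eqref{eq:mean} and Proposition~\ref{prop:identity}, the logarithmic mean of $w$ towards infinity is $\pi/2$.

Insert this into~\eqref{eq:identity} and let $L\to\infty$. The range $R\le1$ contributes $O(1)$. In the range $R\ge1$ the function $w-\pi/2$ contributes $o(\log L)$. If the sum over $j$ is not empty, its contribution is comparable to $L^{s_1}$. So $\|J_L-L\|^2$ is $o(L\log L)$ if $\xi=0$, and is comparable to $L^{1+s_1}$ otherwise. The statements about $\Lambda$ follow from~\eqref{eq:theta}.
\end{proof}

\section{Pairs of cylinders}\label{sec:cyl}

In this section we show that $\Lambda>1/2$ unless $\cM$ consists of torus covers. The gain over $1/2$ comes from the cusps, as in Beardon's theorem on the critical exponent of a Fuchsian group with parabolic elements (\cite{Bea}).

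Let $C,C'$ be non-parallel maximal cylinders on $X\in\cM$. Denote by $v,v'$ the holonomies of their core curves, oriented so that $v\wedge v'>0$, and by $\iota$ the number of crossings of the core curves. We call the pair \emph{unbalanced} if $\iota\ne v\wedge v'$.

\begin{Lemma}\label{lem:unbalanced}
If no surface in $\cM$ has an unbalanced pair, then $\cM$ consists of torus covers.
\end{Lemma}

\begin{proof}
Every $X\in\cM$ has cylinders in a dense set of directions (\cite{Mas}). Fix two non-parallel ones. They persist on nearby surfaces, so $v\wedge v'=\iota\cdot\mathrm{area}$ on an open subset of the cone over $\cM$, where $\iota\ne0$.

In period coordinates this cone is the complexification of a real vector space. Both sides of the equation are alternating forms on that space, evaluated at $(\mathrm{Re}\,\omega,\mathrm{Im}\,\omega)$. The form on the left has rank two, and hence so does the intersection form. The image of the space in absolute cohomology is symplectic (\cite{AEM}), so it is the tautological plane.

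Next, the ratio of the circumferences of two parallel cylinders equals the ratio of their crossing numbers with a transverse cylinder, so it is rational. By a theorem of Wright (\cite[Theorem~7.1]{Wri}), the field of definition of $\cM$ is contained in the field generated by such ratios. It is therefore $\QQ$. So the tautological plane of $X$ is rational, which means that the absolute periods of $\omega$ form a lattice.
\end{proof}

\begin{Prop}\label{prop:strict}
If some surface in $\cM$ has an unbalanced pair, then $\Lambda>1/2$.
\end{Prop}

\begin{proof}
By Proposition~\ref{prop:top} it suffices to show that $\|J_L-L\|^2\gg L\log L$ for large $L=e^t$.

To a pair $(C,C')$ with areas $a,a'$ we attach the matrix $G=(v\wedge v')^{-1/2}(v,v')$ in $\SL$. Fix $\eta>0$ and a compact set $K_0\subset\cM$. Call the pair \emph{good} if
\[
a,a'\ge\eta,\qquad\eta\le v\wedge v'\le\eta^{-1},\qquad
\Bigl|\frac\iota{v\wedge v'}-1\Bigr|\ge\eta,\qquad G^{-1}X\in K_0 .
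\]
These conditions are $\SL$-invariant. So the expected number of good pairs with $G$ in a given set defines a left invariant measure on $\SL$, which is finite on compact sets. Having an unbalanced pair is an open condition, so this measure is nonzero for suitable $\eta$ and $K_0$. It is then a positive multiple of the Haar measure $dG_{11}\,dG_{12}\,dG_{21}/|G_{11}|$.

For a large constant $t_0$, let $n(X)$ be the number of good pairs with
\[
G_{11}=e^{-s}\ \text{ for some }0\le s\le t-t_0,\qquad|G_{12}|\le e^{-t},\qquad|G_{21}|\le1 .
\]
Then $\int n\,d\nu\gg te^{-t}$ for large $t$.

We claim that $n(X)$ is bounded independently of $X$ and $t$. For each pair that is counted, the matrix $g_sG$ is bounded. So $g_sX$ lies in a fixed compact set $K_1$, and both cylinders have bounded circumference on $g_sX$. Suppose that another such pair has parameter $s'>s$. On the surface $g_{s'}X\in K_1$, the cylinder $C'$ of the first pair has circumference $O(e^{-t_0}+e^{s-s'})$. If $t_0$ is large, this forces $s'-s\le t_0$. Thus all the cylinders involved have bounded circumference on one surface of $K_1$, and the claim follows. In particular
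\[
\nu(\{n>0\})\gg te^{-t}.
\]

Let $(C,C')$ be a pair counted by $n(X)$. Fix $\chi\in C_c^\infty((0,1))$ with integral one. Let $f_1$ be the function on $C$ given by $\chi$ of the height, normalized to range over $(0,1)$, and extend it by zero. Define $f_2$ in the same way on $C'$. The normalized height in $C$ has derivative $\pm(v\wedge w)/a$ along a vector $w$. Hence $\partial_1f_1=O(G_{21})=O(1)$, and likewise $\partial_2f_2=O(G_{12})=O(1/L)$.

The set $C\cap C'$ consists of $\iota$ parallelograms of area $aa'/(v\wedge v')$. On each of them the two normalized heights are affine coordinates ranging over $(0,1)^2$. Therefore
\[
\Bigl|\int f_1f_2-\int f_1\int f_2\Bigr|=aa'\Bigl|\frac\iota{v\wedge v'}-1\Bigr|\ge\eta^3 .
\]
Lemma~\ref{lem:test} now gives $\|J_L-L\|_X\gg L$ whenever $n(X)>0$. Integrating the square yields $\|J_L-L\|^2\gg L^2te^{-t}=L\log L$.
\end{proof}

\section{Pointwise asymptotics}\label{sec:proofs}

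In this section we pass from the expansion~\eqref{eq:expansion} in $L^2$ to the statements of the introduction.

\subsection{Generic surfaces}

\begin{Lemma}\label{lem:max}
For $\eta>0$ let $E_\eta(R)=F(R)-\sum_{s_j>\eta}\kappa_jR^{1+s_j}$. There is $\Phi\in L^2(\cM^{(2)})$ such that almost everywhere $|E_\eta(R)|\le\Phi\,R^{1+2\eta}$ for all $R\ge1$.
\end{Lemma}

\begin{proof}
We use the dyadic method of Rademacher and Menshov, as in \cite{Sch}. The function $E_\eta(R)$ is the projection of $F(R)$ to the spectral subspace $S\le\eta^2$. Applying Proposition~\ref{prop:wave} to a disc and to an annulus gives, for $R\ge1$ and $1\le a<b\le2$,
\[
\|E_\eta(R)\|^2\ll R^{2+2\eta},\qquad\|E_\eta(bR)-E_\eta(aR)\|^2\ll(b-a)R^{2+2\eta}.
\]
For an integer $m\in[2^n,2^{n+1}]$, the interval $[2^n,m]$ is a union of at most $n+1$ dyadic intervals of distinct lengths. For each length, the squared norms of the increments of $E_\eta$ over all dyadic subintervals of $[2^n,2^{n+1}]$ add up to $O(2^{n(2+2\eta)})$. By the Cauchy--Schwarz inequality,
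\[
\Bigl\|\max_{2^n\le m\le2^{n+1}}|E_\eta(m)|\Bigr\|^2\ll(n+1)^2\,2^{n(2+2\eta)} .
\]
Summing over $n$ shows that $\sup_mm^{-1-2\eta}|E_\eta(m)|$ is square integrable.

For $m\le R\le m+1$, the monotonicity of $N$ gives
\[
|E_\eta(R)|\le|E_\eta(m)|+|E_\eta(m+1)|+O\Bigl(R+R\sum_{s_j>\eta}|\kappa_j|\Bigr),
\]
and the sum on the right is finite.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:general} and~\ref{thm:main}]
The expansion and~\eqref{eq:poisson} were established in Section~\ref{sec:wave}. By Proposition~\ref{prop:top}, the sequence $(s_j)$ is empty exactly when $\Lambda\le1/2$, and otherwise $2\Lambda=1+s_1<2$. Lemma~\ref{lem:max} gives ii), and it gives~\eqref{eq:main} with $\kappa=\kappa_1$ in case~i). It remains to check the two properties of $\kappa$.

On almost every Teichm\"uller disc, $\kappa$ agrees almost everywhere with an eigenfunction of the hyperbolic Laplacian, which is real analytic. The union of the discs on which this eigenfunction vanishes identically is an invariant set. It is a null set, by ergodicity and because $\kappa\ne0$. On the other discs the zeros form a null set. So $\kappa$ is nonzero almost everywhere.

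For positivity, note first that $F(R)$ is a symmetric kernel that annihilates the constants, and hence so is $\kappa$. Let $f\in L^2(X)$ be real with mean zero. Denote by $\sigma_\vartheta$ its spectral measure for the unit speed flow in direction $\vartheta$. Then
\begin{equation}\label{eq:q}
q_X(f,R):=\int_{\RR^2}\frac{e^{-|v|/R}}{|v|}\int_Xf(x+v)f(x)\,dx\,dv
=\int_0^\pi\!\!\int_\RR\frac{2R\,d\sigma_\vartheta(\tau)}{1+R^2\tau^2}\,d\vartheta\ \ge0 .
\end{equation}
On the other hand, \eqref{eq:kernel} gives
\[
q_X(f,R)=\int_0^\infty\langle F(r)f,f\rangle\Bigl(\frac1{r^2}+\frac1{rR}\Bigr)e^{-r/R}\,dr ,
\]
where $|\langle F(r)f,f\rangle|\le\pi r^2\langle f,f\rangle$. By Lemma~\ref{lem:max}, for almost every $X$ the kernels $r^{-2\Lambda}F(r)$ converge to $\kappa$ in $L^2(X\times X)$ as $r\to\infty$. Since $2\Lambda>1$, it follows that
\begin{equation}\label{eq:qlim}
\lim_{R\to\infty}R^{1-2\Lambda}q_X(f,R)=\bigl(\Gamma(2\Lambda-1)+\Gamma(2\Lambda)\bigr)\langle\kappa f,f\rangle .
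\end{equation}
Thus $\langle\kappa f,f\rangle\ge0$, and Theorem~\ref{thm:general} is proved. Theorem~\ref{thm:main} follows from it by Lemma~\ref{lem:unbalanced} and Proposition~\ref{prop:strict}.
\end{proof}

\subsection{Veech surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:veech}]
Let $\cM$ be the closed orbit of $X$. If $X$ is non-arithmetic, then it is not a torus cover, so $\Lambda>1/2$ by Theorem~\ref{thm:main}.

We identify each surface $GX$ with $X$ by the affine map. An $\SO$-invariant function $\Theta\in L^2(\cM^{(2)})$ then becomes a locally square integrable function on the hyperbolic plane with values in $L^2(X\times X)$. If $\Theta$ lies in the domain of $S$, elliptic regularity and the Sobolev embedding in dimension two show that it has a continuous representative, with
\begin{equation}\label{eq:sobolev}
\|\Theta\|_X\ll\|\Theta\|+\|S\Theta\| .
\end{equation}
In particular this defines $\kappa_{GX}$ for every $G$. These kernels are positive semi-definite by continuity. For $\Theta=F_{\vp_R}$ the continuous representative is the actual centered count, since $G\mapsto N_{\vp_R\circ G}$ is continuous in $L^1(X\times X)$ by~\eqref{eq:kernel}.

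We have $F_{\vp_R}=-\int_0^\infty F(R\rho)\vp'(\rho)\,d\rho$. By~\eqref{eq:expansion}, its component in the eigenspace $\bs=s_1$ is the second term in the theorem. The remaining part $\Theta$ has norm $O(R^{2\Lambda-\delta})$. By~\eqref{eq:S}, the function $S\Theta$ is the corresponding remainder for $(r\partial_r+1)^2\vp$, so it satisfies the same bound. The expansion now follows from~\eqref{eq:sobolev}.

Finally we show that $\kappa_X\ne0$. A matrix $G$ distorts angles by a factor of at most $\|G\|^2$ and speeds by a factor of at most $\|G\|$. So~\eqref{eq:q} gives $q_{GY}(f,R)\le\|G\|^4q_Y(f,R)$ for every $Y\in\cM$. By~\eqref{eq:qlim}, the inequality of operators
\[
0\le\kappa_{GY}\le\|G\|^4\kappa_Y
\]
holds for almost all $Y$ and $G$, and by continuity for all of them. If $\kappa_X$ were zero, then $\kappa$ would vanish identically, contrary to Theorem~\ref{thm:general}.
\end{proof}

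\begin{thebibliography}{BNRW20}

\bibitem[ACM19]{ACM}
J.~Athreya, Y.~Cheung, and H.~Masur.
Siegel--Veech transforms are in $L^2$.
{\em J. Mod. Dyn.} 14 (2019).

\bibitem[AEM17]{AEM}
A.~Avila, A.~Eskin, and M.~M\"oller.
Symplectic and isometric $\mathrm{SL}(2,\RR)$-invariant subbundles of the Hodge bundle.
{\em J. Reine Angew. Math.} 732 (2017).

\bibitem[AFM23]{AFM}
J.~Athreya, S.~Fairchild, and H.~Masur.
Counting pairs of saddle connections.
{\em Adv. Math.} 431 (2023).

\bibitem[AG13]{AG}
A.~Avila and S.~Gou\"ezel.
Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow.
{\em Ann. of Math.} 178 (2013).

\bibitem[Ath06]{Ath}
J.~Athreya.
Quantitative recurrence and large deviations for Teichm\"uller geodesic flow.
{\em Geom. Dedicata} 119 (2006).

\bibitem[Bea68]{Bea}
A.~Beardon.
The exponent of convergence of Poincar\'e series.
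{\em Proc. London Math. Soc.} 18 (1968).

\bibitem[BF22]{BF}
C.~Burrin and S.~Fairchild.
Pairs in discrete lattice orbits with applications to Veech surfaces.
With an appendix by J.~Chaika. arXiv:2211.14621.

\bibitem[BNRW20]{BNRW}
C.~Burrin, A.~Nevo, R.~R\"uhr, and B.~Weiss.
Effective counting for discrete lattice orbits in the plane via Eisenstein series.
{\em Enseign. Math.} 66 (2020).

\bibitem[CMSZ20]{CMSZ}
D.~Chen, M.~M\"oller, A.~Sauvaget, and D.~Zagier.
Masur--Veech volumes and intersection theory on moduli spaces of Abelian differentials.
{\em Invent. Math.} 222 (2020).

\bibitem[EKMZ18]{EKMZ}
A.~Eskin, M.~Kontsevich, M.~M\"oller, and A.~Zorich.
Lower bounds for Lyapunov exponents of flat bundles on curves.
{\em Geom. Topol.} 22 (2018).

\bibitem[EM01]{EM}
A.~Eskin and H.~Masur.
Asymptotic formulas on flat surfaces.
{\em Ergodic Theory Dynam. Systems} 21 (2001).

\bibitem[EM18]{EMi}
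A.~Eskin and M.~Mirzakhani.
Invariant and stationary measures for the $\mathrm{SL}(2,\RR)$ action on moduli space.
{\em Publ. Math. Inst. Hautes \'Etudes Sci.} 127 (2018).

\bibitem[EMM15]{EMM}
A.~Eskin, M.~Mirzakhani, and A.~Mohammadi.
Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\RR)$ action on moduli space.
{\em Ann. of Math.} 182 (2015).

\bibitem[For02]{For02}
G.~Forni.
Deviation of ergodic averages for area-preserving flows on surfaces of higher genus.
{\em Ann. of Math.} 155 (2002).

\bibitem[For06]{For06}
G.~Forni.
On the Lyapunov exponents of the Kontsevich--Zorich cocycle.
In {\em Handbook of dynamical systems}, Vol.~1B. Elsevier, 2006.

\bibitem[LP82]{LP}
P.~Lax and R.~Phillips.
The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces.
{\em J. Funct. Anal.} 46 (1982).

\bibitem[Mas86]{Mas}
H.~Masur.
Closed trajectories for quadratic differentials with an application to billiards.
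{\em Duke Math. J.} 53 (1986).

\bibitem[NRW20]{NRW}
A.~Nevo, R.~R\"uhr, and B.~Weiss.
Effective counting on translation surfaces.
{\em Adv. Math.} 360 (2020).

\bibitem[Rog55]{Rog}
C.~A. Rogers.
Mean values over the space of lattices.
{\em Acta Math.} 94 (1955).

\bibitem[Sch60]{Sch}
W.~Schmidt.
A metrical theorem in geometry of numbers.
{\em Trans. Amer. Math. Soc.} 95 (1960).

\bibitem[Vee98]{Vee}
W.~Veech.
Siegel measures.
{\em Ann. of Math.} 148 (1998).

\bibitem[Wri15]{Wri}
A.~Wright.
Cylinder deformations in orbit closures of translation surfaces.
{\em Geom. Topol.} 19 (2015).

\bibitem[Zor97]{Zor97}
A.~Zorich.
Deviation for interval exchange transformations.
{\em Ergodic Theory Dynam. Systems} 17 (1997).

\bibitem[Zor06]{Zor06}
A.~Zorich.
Flat surfaces.
In {\em Frontiers in number theory, physics, and geometry~I}. Springer, 2006.

\end{thebibliography}

\end{document}
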